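\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Nodal sets for partially analytic coefficients]{On the nodal set of solutions to elliptic equations with partially analytic coefficients, with applications to Yau's conjecture and to degenerate operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B05, 35J15, 35J70, 35R11, 58J50}
\keywords{Nodal set, Yau's conjecture, partial analyticity, doubling index, degenerate equations}

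\begin{abstract}
We study $\dv(A\nabla u)=0$ in $\R^d$ when $A$ is only Lipschitz in $k$ variables and is analytic in the others. For $k=2$ and every $d$, we prove that a solution with doubling index $\NN$ has nodal measure $O(\NN\log^4\NN)$. This is the bound conjectured by Lin, up to the logarithm. For $k\ge3$ we obtain the exponent $k-1+\varepsilon$, again independently of $d$. It follows that Yau's conjecture holds up to a logarithmic factor on every smooth closed manifold of cohomogeneity at most two. The estimates extend to the degenerate or singular operators that localize fractional powers of elliptic operators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central problem on nodal sets $\Gamma(u)=\{u=0\}$ is to bound their measure by the growth of $u$. Yau \cite{Yau} conjectured that $\Hh^{d-1}(\Gamma(\phi))$ is comparable to $\sqrt\lambda$ for an eigenfunction $\phi$ with eigenvalue $\lambda$ on a closed $d$-manifold. The local counterpart, due to Lin \cite{Lin}, predicts a bound that is linear in the frequency. Both statements hold for analytic coefficients \cite{DF,Lin}, and there are weaker bounds in Gevrey and Denjoy--Carleman classes \cite{He,Li}. For smooth coefficients, Hardt and Simon \cite{HS} proved a superexponential upper bound. Logunov \cite{Lo1,Lo2} proved a polynomial one, together with Yau's lower bound.

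The smooth case was clarified only recently. Yau's upper bound holds on surfaces \cite{OA1}. It fails in dimensions three and four \cite{OA2}, and fails by a power in dimension five \cite{OA3}. Xu, Yau and Zhang \cite{XYZ} then showed that the optimal exponent tends to infinity like $(d/\log d)^{2/3}$. Thus the conjectured exponent is correct in two situations, analytic coefficients and dimension two, which are treated by unrelated methods.

Many equations are in neither situation but share features of both. An example is
\begin{equation}\label{ext}
\dv\big(|t|^a\,\overline A(z)\nabla v\big)=0,\qquad \overline A=\begin{pmatrix}A(z)&0\\0&1\end{pmatrix},\qquad (z,t)\in\R^n\times\R,
\end{equation}
with $a\in(-1,1)$. This is the extension problem \cite{CS,StT} for $(-L)^s$, where $L=\dv(A\nabla)$ and $a=1-2s$. Sire, Terracini and Tortone \cite{STT} described the structure of nodal sets for such operators with Lipschitz $A$. Using analyticity, they also proved a linear bound for $s$-harmonic functions when $A=I$. They raised the problem of bringing the methods of Logunov and Malinnikova to this setting. Off the characteristic manifold $\Sigma=\{t=0\}$, the coefficients of \eqref{ext} are rough in $z$ but analytic in $t$. Metrics with continuous symmetries have the same mixed character.

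We show that analytic variables, however many, do not contribute to the exponent. Let $2\le k\le d$, put $m=d-k$, and write $X=(x,y)\in\R^k\times\R^m$.

\begin{definition}
A real symmetric matrix function $A$ on $B_1\subset\R^d$ belongs to $\mathcal A_k(\Lambda)$ if $\Lambda^{-1}I\le A\le\Lambda I$ and $A$ has a $\Lambda$-Lipschitz extension to
$$\{(x,y+i\eta):(x,y)\in B_1,\ |\eta|<1/\Lambda\}$$
that is holomorphic in $y+i\eta$. We call $x$ the \emph{rough} variables.
\end{definition}

No block or product structure is assumed. Fix $\varepsilon>0$, and for $N\ge2$ set
$$F_2(N)=N\log^4N,\qquad F_k(N)=N^{k-1+\varepsilon}\quad(k\ge3).$$
We measure the growth of $u$ by
$$\NN(u)=2+\log\frac{\sup_{B_1}|u|}{\sup_{B_{1/2}}|u|},$$
which plays the role of the Almgren frequency. Our main result is the following.

\begin{theorem}\label{main}
Let $A\in\mathcal A_k(\Lambda)$, and let $u\not\equiv0$ be a bounded real solution of $\dv(A\nabla u)=0$ in $B_1\subset\R^d$. Then
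$$\Hh^{d-1}(\Gamma(u)\cap B_{1/2})\le C\,F_k(\NN(u)),$$
where $C$ depends only on $d$ and $\Lambda$, and also on $\varepsilon$ if $k\ge3$.
\end{theorem}

The theorem applies to eigenfunctions. Case (ii) below assumes no analyticity of the metric and no symmetry of the eigenfunction.

\begin{theorem}\label{yau}
Let $(\mathcal M,g)$ be a smooth closed connected $d$-manifold, and let $2\le k\le d$. Assume that either
\begin{itemize}
\item[(i)] every point is the centre of a chart in which $g\in\mathcal A_k(\Lambda)$ for some $\Lambda$, or
\item[(ii)] the isometry group has an orbit of codimension at most $k$.
\end{itemize}
Then every real eigenfunction $\phi$ with eigenvalue $\lambda\ge4$ satisfies $\Hh^{d-1}(\Gamma(\phi))\le CF_k(\sqrt\lambda)$, with $C$ independent of $\phi$ and $\lambda$. For $k=2$, together with \cite{Lo2}, this gives
$$c\sqrt\lambda\le\Hh^{d-1}(\Gamma(\phi))\le C\sqrt\lambda\,\log^4\lambda .$$
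\end{theorem}

The last estimate holds, for instance, on every smooth closed three-manifold with a nontrivial Killing field. Our third result concerns \eqref{ext}.

\begin{theorem}\label{deg}
Let $a\in(-1,1)$, and let $A\in\mathcal A_k(\Lambda)$ on the unit ball of $\R^n$. Let $v\not\equiv0$ be a bounded weak solution of \eqref{ext} in $B_1\subset\R^{n+1}$ that is even in $t$. Then
$$\Hh^n(\Gamma(v)\cap B_{1/2})\le C(n,a,\Lambda,\varepsilon)\,F_k(\NN(v)).$$
\end{theorem}

In particular, the extension of an $(-L)^s$-harmonic function in the plane has nodal area $O(\NN\log^4\NN)$ for every Lipschitz $A$.

For $k=2$ the power of $\NN$ is optimal, as harmonic polynomials show. We do not know whether the logarithm can be removed. Products of the examples in \cite{OA2,OA3,XYZ} with flat tori show that the linear bound is false for $k\ge3$, that it is false by a power for $k\ge5$, and that the exponent must tend to infinity with $k$. We do not claim that $k-1$ is optimal for $k\ge3$. For large $k=d$ the bound of \cite{XYZ} is better, and the point of our estimate is that it does not depend on $d$. Theorem \ref{deg} concerns the nodal set in $\R^{n+1}$, and gives no estimate for its trace on $\Sigma$.

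The proof rests on an alternative at every scale. We attach to each cube a number $Y$ that measures the growth of $u$ in the complexified variables $y$. Plurisubharmonicity bounds the average of $Y$, in the spirit of \cite{DF}. On a cube where $Y$ is negligible, we prove that the logarithmic blow-up of $u$ depends only on $x$, and satisfies the differential inequality of a $k$-dimensional problem. This step is reminiscent of unique continuation for partially analytic coefficients \cite{Ta,RZ}, where pseudoconvexity is needed only at zero frequency in the analytic variables.

For $k=2$ the blow-up is subharmonic. We then use the idea, introduced for surfaces in \cite{OA1}, of subtracting affine functions from one scale to the next. The logarithmic profiles, the two-parameter commutator argument and the affine approximation below are adapted from that paper. Logunov's combinatorial lemma ends the iteration, and the argument near $\Sigma$ follows \cite{LMNN}.

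Section \ref{s2} recalls the properties of the doubling index and reduces the problem to counting cubes. Section \ref{s3} estimates $Y$, and Section \ref{s4} contains the blow-up analysis. Theorem \ref{main} is proved in Section \ref{s5} for $k=2$ and in Section \ref{s6} for $k\ge3$. The last two sections prove Theorems \ref{yau} and \ref{deg}.

\section{The doubling index}\label{s2}

In Sections \ref{s2}--\ref{s6}, $u$ is as in Theorem \ref{main}, normalized by $\sup_{B_1}|u|=1$, and $\NN=\NN(u)$. Cubes are closed and parallel to the axes. We write $\ell=\ell(Q)$ for the side of $Q$ and $tQ$ for its concentric dilate, and we set $R=200d$. A cube is \emph{admissible} if it lies in $B_{5/8}$ and its side is less than a small constant depending on $d$ and $\Lambda$. Given an integer $D$, the \emph{children} of $Q$ are its $D^d$ equal subcubes, and $\av_q$ is the average over them. Define
$$N(Q)=\sup_{X\in Q,\ r\le\ell(Q)}\log\frac{\sup_{B_{10dr}(X)}|u|}{\sup_{B_r(X)}|u|}.$$
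Clearly $N(q)\le N(Q)$ if $q\subset Q$. The following known facts use only ellipticity and the Lipschitz bound.

\begin{lemma}\label{known}
There are constants $C,N_0,D_0$, depending only on $d$ and $\Lambda$, such that the following holds for every admissible cube $Q$.
\begin{itemize}
\item[(a)] The quantity $n(X,r)=\log(\sup_{B_{2r}(X)}|u|/\sup_{B_r(X)}|u|)$ satisfies $n(X,r)\le Cn(X,r')+C$ for $2r\le r'\le1/16$ and $X\in B_{3/4}$. Moreover $N(Q)\le C\NN$.
\item[(b)] If $D\ge D_0$, at most $D^{d-1}/2$ children satisfy $N(q)\ge\max\{N(Q)/2,N_0\}$.
\item[(c)] If $N(Q)\le N_1$, then $\Hh^{d-1}(\Gamma(u)\cap Q)\le C(d,\Lambda,N_1)\,\ell^{d-1}$.
\item[(d)] $\int_{B_{3/4}}\big|\log|u|\big|\le C\NN$.
\end{itemize}
\end{lemma}

Part (a) is the almost monotonicity of the frequency \cite{GL} combined with the three ball inequality; see \cite[\S2.3]{LM}. Part (b) is Logunov's lemma, in the form \cite[Lemma A]{LM}. Part (c) is due to \cite{HS}; see \cite[Lemma 3.1]{LM}. Part (d) follows by integrating the Remez inequality \cite[Lemma 4.2]{LM}.

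Following \cite{OA1}, for $b\in\R^k$ we introduce the \emph{excess}
$$E(Q,b)=\log\frac{\|e^{-b\cdot x}u\|_{L^2(RQ)}}{\|e^{-b\cdot x}u\|_{L^2(Q)}},\qquad E(Q)=E(Q,0).$$
By (a) with $r'=20d\ell$ and the local boundedness of solutions,
\begin{equation}\label{nE}
n(X,r)\le C(1+E(Q))\qquad\text{for }X\in3Q,\ r\le10d\ell .
\end{equation}
Consequently
\begin{equation}\label{NE}
N(Q)\le C\big(1+E(Q,b)+|b|\ell\big).
\end{equation}

Fix an admissible cube $Q_0$ of side $\ell_0$ and a threshold $N_1\ge N_0$. Let $\TT(\ell)$ be the family of dyadic subcubes of $Q_0$ of side $\ell$ with $N(Q)>N_1$, and put $T(\ell)=\ell^{d-1}\#\TT(\ell)$. Every dyadic ancestor of such a cube also has $N>N_1$.

\begin{lemma}\label{count}
There is $\gamma=\gamma(d,\Lambda)$ such that, for every power of two $D\ge2$,
$$\Hh^{d-1}(\Gamma(u)\cap Q_0)\le C(d,\Lambda,N_1,D)\Big(1+\sum_{j\ge0:\ D^j\le\NN^\gamma}T(D^{-j}\ell_0)\Big).$$
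\end{lemma}

\begin{proof}
Fix a power of two $D_*\ge D_0$, and choose $\alpha$ with $D_*2^{-\alpha}\le1/4$. By Lemma \ref{known}(b), when $\ell$ is divided by $D_*$, the sum $\sum_{\TT(\ell)}N(Q)^\alpha\ell^{d-1}$ is multiplied by at most $\frac12+D_*2^{-\alpha}\le\frac34$. Since also $T(\ell/2)\le2T(\ell)$, we obtain
$$T(2^{-j}\ell_0)\le C\NN^\alpha2^{-cj}.$$
In particular, the set of points that lie in a cube of $\TT(2^{-j}\ell_0)$ for every $j$ is $\Hh^{d-1}$-null. Any other point of $Q_0$ lies in a maximal dyadic cube with $N\le N_1$. Lemma \ref{known}(c) therefore bounds the nodal measure by $C(1+\sum_jT(2^{-j}\ell_0))$. With $\gamma=\alpha/c$, the terms with $2^j>\NN^\gamma$ have bounded sum. For the remaining terms, use $T(\ell/2)\le2T(\ell)$ again.
\end{proof}

\section{Growth in the analytic variables}\label{s3}

We first recall that $u$ inherits the partial analyticity of $A$. The proof is the usual parameter trick (see \cite{An}).

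\begin{lemma}\label{holo}
There are $\rho,C>0$, depending only on $d$ and $\Lambda$, such that $u$ extends continuously to $\{(x,y+i\eta):(x,y)\in B_{3/4},\ |\eta|<\rho\}$, holomorphically in $y+i\eta$, with $|u|\le C$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(B_{7/8})$ equal to $1$ on $B_{4/5}$. For small $\zeta\in\C^m$ let $\Theta_\zeta(X)=X+\chi(X)(0,\zeta)$, with Jacobian matrix $\Theta_\zeta'$, and put
$$A_\zeta=(\det\Theta_\zeta')\,(\Theta_\zeta')^{-1}(A\circ\Theta_\zeta)(\Theta_\zeta')^{-T}.$$
The map $\zeta\mapsto A_\zeta\in L^\infty$ is holomorphic, and $\|A_\zeta-A\|_\infty\le C|\zeta|$.

The operator $\dv(A\nabla)$ is an isomorphism from $W^{1,2d}_0(B_{9/10})$ to $W^{-1,2d}(B_{9/10})$. A Neumann series gives a unique $u_\zeta\in u+W_0^{1,2d}(B_{9/10})$ with $\dv(A_\zeta\nabla u_\zeta)=0$. It is holomorphic in $\zeta$ and bounded in $W^{1,2d}\subset C^0$. For real $\zeta$, uniqueness gives $u_\zeta=u\circ\Theta_\zeta$. Hence $\zeta\mapsto u_\zeta(x,y)$ extends $\zeta\mapsto u(x,y+\zeta)$ for $(x,y)\in B_{3/4}$.
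\end{proof}

Write an admissible cube as $Q=P\times I\subset\R^k\times\R^m$. Let $I^\C$ be the closed polydisc with the same centre as $I$ and all radii equal to $R\ell$. Given an integer $M\ge1$, divide $RP$ into $M^k$ equal cubes $\omega$, and define
$$W_\omega(y)=\frac12\log\fint_\omega|u(x,y)|^2dx,\qquad Y_M(Q)=\sum_\omega\Big(\sup_{I^\C}W_\omega-\fint_{RI}W_\omega\,dy\Big).$$
Each $W_\omega$ is plurisubharmonic, and each term of $Y_M$ is nonnegative. If $m=0$, then $Y_M=0$. The small cubes $\omega$ will let us use the same quantity $Y_M$ for all the weights $e^{-b\cdot x}$ that occur.

\begin{proposition}\label{Ybound}
If $Q_0$ is divided into equal cubes $Q$ of side $\ell$, then
$$\sum_QY_M(Q)\,\ell^{d-1}\le C(d,\Lambda,\ell_0)\,M^k\NN\log(1/\ell).$$
\end{proposition}

\begin{proof}
Write $Q_0=P_0\times I_0$ and $r=2R\ell$. We start with one complex variable. Let $\mathcal I$ be a real interval of length $R\ell_0$, and let $w\le C$ be subharmonic in a concentric disc of fixed radius much larger than $R\ell_0$. Near the $r$-neighbourhood of $\mathcal I$, the Riesz representation gives $w=h+\int\log|\cdot-\zeta|\,d\mu(\zeta)$ with
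$$\mu(\C)+\|\nabla h\|_\infty\le C\int_{\mathcal I}(1+|w|).$$
Therefore
$$\sup_{|\zeta'|\le r}w(t+\zeta')-w(t)\le r\|\nabla h\|_\infty+\int\log\Big(1+\frac r{|t-\zeta|}\Big)d\mu(\zeta).$$
Integrating in $t$, we get
\begin{equation}\label{oneD}
\int_{\mathcal I}\Big(\sup_{|\zeta'|\le r}w(t+\zeta')-w(t)\Big)dt\le Cr\log(1/r)\int_{\mathcal I}(1+|w|).
\end{equation}

Now fix $\omega$. Let $W^0=W_\omega$ and $W^i(y)=\sup_{|\zeta|\le r}W^{i-1}(y+\zeta e_i)$ for $1\le i\le m$. These functions are plurisubharmonic, and $W_\omega\le W^i\le C$. Apply \eqref{oneD} to $W^{i-1}$ on the lines parallel to $e_i$, integrate in the other variables, and sum over $i$. This gives
$$\int_{RI_0}(W^m-W_\omega)\le C\ell\log(1/\ell)\int_{RI_0}(1+|W_\omega|).$$
For $y\in RI$ we have $W^m(y)\ge\sup_{I^\C}W_\omega$. For real $y$, Jensen's inequality gives $\fint_\omega\log|u|\,dx\le W_\omega\le0$. The cubes $RI$ have bounded overlap and $|\omega|=(R\ell/M)^k$, so
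$$\sum_I\ell^d\Big(\sup_{I^\C}W_\omega-\fint_{RI}W_\omega\Big)\le CM^k\ell\log(1/\ell)\int_{\omega\times RI_0}\big(1+|\log|u||\big).$$
Sum over $\omega$ and $P$, and use Lemma \ref{known}(d).
\end{proof}

\section{Compactness of blow-up sequences}\label{s4}

This section contains the reduction from $d$ to $k$ variables. We collect all error terms in
$$\mathcal R_M(Q,b)=1+|b|\,\ell\Big(\ell+\frac1M\Big)+Y_M(Q).$$
Consider solutions $u_j$ with matrices in $\mathcal A_k(\Lambda)$, admissible cubes $Q_j$ with centres $X_j$ and sides $\ell_j$, vectors $b_j\in\R^k$, integers $M_j$ and numbers $S_j>0$. Assume that
\begin{equation}\label{hyp}
\ell_j\to0,\qquad M_j\to\infty,\qquad E(Q_j,b_j)\le S_j,\qquad \mathcal R_{M_j}(Q_j,b_j)=o(S_j).
\end{equation}
In particular $S_j\to\infty$. Let $Q_*=P_*\times I_*=[-\frac12,\frac12]^d$. The \emph{blow-up sequence} is
$$U_j(X)=c_j\,e^{-\ell_jb_j\cdot x}\,u_j(X_j+\ell_jX),$$
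with $c_j>0$ chosen so that $\|U_j\|_{L^2(RQ_*)}=1$.

We say that an upper semicontinuous function $\psi$ on an open subset of $\R^k$ satisfies condition (H) if, whenever a quadratic polynomial $\varphi$ touches $\psi$ from above at a point where $\nabla\varphi\ne0$,
\begin{equation*}\tag{H}
\varphi''(\nu,\nu)+\max_{\xi\perp\nu,\ |\xi|=1}\varphi''(\xi,\xi)\ge0,\qquad\nu=\nabla\varphi/|\nabla\varphi| .
\end{equation*}
This expresses that no strictly pseudoconvex Carleman weight touches $\psi$. A condition of the same type governs the examples in \cite[\S2.2]{XYZ}.

\begin{proposition}\label{profile}
Assume \eqref{hyp}. Along a subsequence, there are an upper semicontinuous function $\psi:RP_*\to[-\infty,0]$ with $\sup_{P_*}\psi\ge-1$, and a constant $k\times k$ matrix $\Lambda^{-1}I\le A'\le\Lambda I$, with the following properties.
\begin{itemize}
\item[(i)] Let $\varphi(x)$ be continuous, let $F\subset RP_*$ be compact, let $G\subset RP_*$ be open, and let $V\subset RI_*$ be open and nonempty. Then
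\begin{align*}
\limsup_j\frac1{S_j}\log\sup_{y\in I_*^\C}\|e^{-S_j\varphi}U_j(\cdot,y)\|_{L^2(F)}&\le\sup_F(\psi-\varphi),\\
\liminf_j\frac1{S_j}\log\|e^{-S_j\varphi}U_j\|_{L^2(G\times V)}&\ge\sup_G(\psi-\varphi).
\end{align*}
\item[(ii)] If $k=2$, then $\tilde\psi(x)=\psi((A')^{1/2}x)$ is subharmonic in the interior of its domain.
\item[(iii)] If $b_j=0$ for all $j$, then $\tilde\psi$ satisfies \textup{(H)} there.
\end{itemize}
\end{proposition}

\begin{proof}
We work in the rescaled variables and mostly omit the index $j$. Thus $U=e^{-b\cdot x}u$, where $b$ now stands for $\ell_jb_j$, and $\dv(A\nabla u)=0$. Put $\tau=S+|b|$. By \eqref{hyp},
\begin{equation}\label{small}
\tau\|\nabla A\|_\infty+|b|/M+Y_M=o(S).
\end{equation}
Passing to a subsequence, we may assume that $b/\tau\to\beta$, that $S/\tau\to\sigma$, and that $A$ converges uniformly to a constant matrix $A_0$. Let $A'$ be the upper left $k\times k$ block of $A_0$.

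\emph{Step 1: the profile.} Let $\mu_j(F)=\int_{F\times RI_*}U_j^2$. We may assume that $(2S_j)^{-1}\log\mu_j(G)$ converges in $[-\infty,0]$ for every $G$ in a countable base of $RP_*$. Define $\psi(x)$ as the infimum of these limits over the sets $G$ containing $x$. Then $\psi$ is upper semicontinuous. For compact $F$ and open $G$,
$$\limsup\frac{\log\mu_j(F)}{2S_j}\le\sup_F\psi,\qquad\liminf\frac{\log\mu_j(G)}{2S_j}\ge\sup_G\psi .$$
The first inequality follows from a finite covering and the second from the definition. Since $\mu_j(P_*)\ge e^{-2S_j}$, we have $\sup_{P_*}\psi\ge-1$.

For every $\omega$ we have $\fint_VW_\omega\ge\sup_{I_*^\C}W_\omega-Y_M|RI_*|/|V|$. Also, $b\cdot x$ oscillates by $o(S)$ on $\omega$. By \eqref{small} and Jensen's inequality, the three quantities
$$\sup_{y\in I_*^\C}\int_\omega|U(x,y)|^2dx,\qquad\mu_j(\omega),\qquad\int_{\omega\times V}U^2$$
agree up to factors $e^{o(S)}$, uniformly in $\omega$. The diameters of the cubes $\omega$ tend to zero. Summing over those that meet $F$, or over those contained in $G$, gives (i) for $\varphi=0$. The general case follows by localizing to sets on which $\varphi$ is almost constant.

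\emph{Step 2: localization.} Let a quadratic polynomial $\varphi$ touch $\psi$ from above at an interior point $x_0$. Choose a ball $G$ centred at $x_0$, with closure in the interior of $RP_*$, such that $\psi\le\varphi$ on $\overline G$. Fix $\delta\in(0,1)$ and set
$$X_0=(x_0,0),\quad\Psi=\varphi(x)+\delta|X-X_0|^2,\quad h=b\cdot x+S\Psi,\quad f=e^{-h}u.$$
Let $\Omega=G\times(-2,2)^m$. By (i), every neighbourhood $\Omega'\subset\Omega$ of $X_0$ satisfies
\begin{equation}\label{conc}
\|f\|_{L^2(\Omega')}\ge e^{-o(S)},\qquad\|f\|_{L^2(\Omega\setminus\Omega')}\le e^{-cS},
\end{equation}
with $c=c(\Omega',\delta)>0$.

Take $\chi\in C_c^\infty(G\times(-1,1)^m)$ equal to $1$ near $X_0$, and let $v=\chi f/\|\chi f\|_2$. Since $A$ is Lipschitz, $v\in H^2$. For any fixed cutoff $\eta$ in $\Omega$, testing the equation with $\eta^2e^{-2h}u$ gives $\|\eta\nabla f\|_2\le C\tau\|f\|_{L^2(\operatorname{supp}\eta)}$. Together with \eqref{conc}, this shows that $v^2+\tau^{-2}|\nabla v|^2$ has bounded integral and concentrates at $X_0$. It also shows that
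$$\mathfrak r=e^{-h}\dv(A\nabla(e^hv))\qquad\text{satisfies}\qquad\|\mathfrak r\|_2=o(\tau).$$

\emph{Step 3: the frequency in $y$ is small.} We claim that for large $j$
\begin{equation}\label{yfreq}
\|\nabla_yv\|_2\le C(d)\,\delta S.
\end{equation}
Extend $|y|^2$ as $\sum y_i^2$. Then $f(\cdot,y)$ is holomorphic in $y$ with values in $L^2(G)$, and by (i) its norm is at most $e^{C\delta S}$ on $I_*^\C$.

Let $\pi$ be the Taylor polynomial of $f$ in the variable $y_i$, of degree $n=\lceil C'\delta S\rceil$. If $C'=C'(d)$ is large, Cauchy's estimates show that $f-\pi$ and $\partial_{y_i}(f-\pi)$ are $O(e^{-\delta S})$ in $L^2(\Omega)$. Expansion in Legendre polynomials gives
$$\int_{-2}^2(4-y_i^2)|\partial_{y_i}\pi|^2dy_i\le n(n+1)\int_{-2}^2|\pi|^2dy_i .$$
Integrate this in the other variables. By \eqref{conc} the remainders are negligible and $\|f\|_{L^2(\Omega)}\le2\|\chi f\|_2$. This proves \eqref{yfreq}.

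\emph{Step 4: a Rellich identity.} Put $Z=A\nabla h$ and $q=A\nabla h\cdot\nabla h$. Then
$$\dv(A\nabla v)+qv+2Z\cdot\nabla v+(\dv Z)v=\mathfrak r.$$
Multiplying by $v$, we find
\begin{equation}\label{energy}
\int(A\nabla v\cdot\nabla v-qv^2)=o(\tau).
\end{equation}
Integration by parts gives
\begin{align*}
\int2(Z\cdot\nabla v)\big(\dv(A\nabla v)+qv\big)={}&-2\int A_{il}\,\partial_lv\,\partial_iZ\cdot\nabla v-\int(Z\cdot\nabla q)v^2\\
&+\int(\dv Z)(A\nabla v\cdot\nabla v-qv^2)\\
&+\int(Z\cdot\nabla A_{il})\,\partial_iv\,\partial_lv .
\end{align*}
By \eqref{small}, the Jacobian matrix of $Z$ is $SA_0\Psi''+o(S)$, and
$$Z\cdot\nabla q=2S\Psi''(Z,Z)+o(S\tau^2),\qquad Z\cdot\nabla A=o(S),$$
all uniformly. Since $\Psi''$ is constant, \eqref{energy} shows that the term containing $\dv Z$ is $o(S\tau^2)$. Moreover $\|\mathfrak r-(\dv Z)v\|_2^2=o(S\tau^2)$. Multiplying the equation for $v$ by $2Z\cdot\nabla v$ and using Young's inequality, we obtain
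\begin{equation}\label{rellich}
3\|Z\cdot\nabla v\|_2^2\le2S\int\big(\Psi''(A\nabla v,A\nabla v)+\Psi''(Z,Z)v^2\big)+o(S\tau^2).
\end{equation}
In particular $\|Z\cdot\nabla v\|_2^2=O(S\tau^2)=o(\tau^4)$.

\emph{Step 5: the limit.} Let $\nu=\beta+\sigma\nabla\varphi(x_0)$ and $\bar\nu=(\nu,0)$, so that $\nabla h(X_0)/\tau\to\bar\nu$. Let $\Xi_\delta\ge0$ be a limit point of the matrices $\tau^{-2}\int\nabla v\otimes\nabla v$. By \eqref{energy}, \eqref{rellich} and the concentration at $X_0$,
\begin{gather*}
\tr(A_0\Xi_\delta)=A'\nu\cdot\nu,\qquad\Xi_\delta A_0\bar\nu=0,\\
\tr(A_0\Psi''A_0\Xi_\delta)+\Psi''(A_0\bar\nu,A_0\bar\nu)\ge0 .
\end{gather*}
Let $\delta\to0$. By \eqref{yfreq}, a limit point $\Xi$ of $\Xi_\delta$ vanishes outside its upper left $k\times k$ block. If $\nu\ne0$, this block is a convex combination of matrices $\xi\otimes\xi$, where
$$\xi\in\R^k,\qquad A'\xi\cdot\xi=A'\nu\cdot\nu,\qquad A'\xi\cdot\nu=0.$$
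At least one of these vectors satisfies
\begin{equation}\label{bracket}
\varphi''(A'\nu,A'\nu)+\varphi''(A'\xi,A'\xi)\ge0 .
\end{equation}
If $b=0$, then $\nu=\nabla\varphi(x_0)$, and \eqref{bracket} is (iii).

If $k=2$, then \eqref{bracket} says that $\tr(A'\varphi'')\ge0$. Since $|\beta|+\sigma=1$, at most one value of $\nabla\varphi(x_0)$ gives $\nu=0$. After adding a linear function to $\tilde\psi$, we may thus assume that every upper test with nonzero gradient has nonnegative Laplacian. This property survives truncation from below and sup-convolution. The resulting functions are semiconvex, and their Hessian vanishes almost everywhere on the set where their gradient does. They are therefore subharmonic, and so is their decreasing limit $\tilde\psi$.
\end{proof}

\section{Measure estimates with two rough variables}\label{s5}

In this section $k=2$. The first step is a decay estimate for the excess.

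\begin{proposition}\label{step}
There are a power of two $D\ge D_0$ and integers $C_0,K$, depending only on $d$ and $\Lambda$, with the following property. Let $Q$ be admissible with $\ell\le1/K$, let $b\in\R^2$ and $M\ge K$, and put $S=E(Q,b)+K\mathcal R_M(Q,b)$. Then there are vectors $b_q\in\R^2$, indexed by the children of $Q$, such that
$$\av_q|b_q-b|\le\frac{C_0S}\ell,\qquad\av_qE(q,b_q)\le\frac S{2D}.$$
\end{proposition}

\begin{proof}
We first treat a profile $\psi$ given by Proposition \ref{profile}, as in \cite[\S3]{OA1}. Put $\mathcal K(x)=\log|(A')^{-1/2}x|$. Since $\psi\le0$ and $\sup_{P_*}\psi\ge-1$, the Riesz representation gives
$$\psi=h+\mathcal K*\mu\ \text{ on }2P_*,\qquad\operatorname{supp}\mu\subset3P_*,\qquad\mu(\R^2)+\|h\|_{C^2(2P_*)}\le C.$$
Let $D\ge R$. For a child $q=P_q\times I_q$ of $Q_*$, let $x_q$ be the centre of $P_q$, and set
$$e_q=\nabla h(x_q)+\int_{|x'-x_q|>2R/D}\nabla\mathcal K(x_q-x')\,d\mu(x').$$
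For $h$ and for the sources with $|x'-x_q|>2R/D$ we use Taylor's formula. For each remaining source, scaling shows that the supremum of $\mathcal K(\cdot-x')$ on $RP_q$ exceeds its mean on $P_q$ by at most $C$. Hence
\begin{align*}
\Delta_q&:=\sup_{RP_q}(\psi-e_q\cdot x)-\fint_{P_q}(\psi-e_q\cdot x)\\
&\le\frac C{D^2}+C\int\frac{d\mu(x')}{1+D^2|x'-x_q|^2}.
\end{align*}
Summing over the planar grid of centres $x_q$ gives
$$\av_q\Delta_q\le C_0D^{-2}\log D,\qquad\av_q|e_q|\le C_0,$$
with $C_0$ independent of $D$ and $\psi$. Fix $D$ so that $C_0D^{-2}\log D\le1/(4D)$.

Suppose that no $K$ works for these $C_0$ and $D$. Counterexamples with $K=j$ satisfy \eqref{hyp}, so they have a profile $\psi$. Take $b_q=b_j+S_je_q/\ell_j$. These vectors satisfy the first inequality. By Proposition \ref{profile}(i), $\limsup E(q,b_q)/S_j\le\Delta_q$ for each child. So the second inequality also holds for large $j$, a contradiction.
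\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $k=2$]
Cover $B_{1/2}$ by boundedly many admissible cubes $Q_0$ of a fixed side $\ell_0\le1/K$. Let $J$ be the largest integer with $D^J\le\NN^\gamma$, and set
$$\ell_j=D^{-j}\ell_0,\qquad M=J+K\le C\log\NN,\qquad\TT=\bigcup_{j\le J}\TT(\ell_j),\qquad T=\sum_{j\le J}T(\ell_j).$$
By Lemma \ref{count}, it suffices to prove that $T\le C\NN M^4$ for a suitable $N_1=N_1(d,\Lambda)$. The constants below do not depend on $N_1$.

Starting from $b_{Q_0}=0$, Proposition \ref{step} assigns a vector $b_Q$ to every descendant of $Q_0$. The quantity $G(Q)=|b_Q|+2C_0E(Q,b_Q)/\ell(Q)$ satisfies
\begin{align*}
\av_qG(q)&\le G(Q)+\frac{2C_0K}\ell\mathcal R_M(Q,b_Q)\\
&\le\Big(1+C\ell+\frac CM\Big)G(Q)+\frac C\ell\big(1+Y_M(Q)\big).
\end{align*}
Because $M\ge J$, the products $\prod_{i<j}(1+C\ell_i+C/M)$ are bounded for $j\le J$.

Let $\mathcal F\subset\TT$ be a family of cubes with disjoint interiors. Divide $G$ in generation $j$ by the $j$-th product, and telescope over the strict ancestors of the cubes in $\mathcal F$. All these ancestors lie in $\TT$, so
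$$\sum_{\mathcal F}G(Q)\ell(Q)^d\le CG(Q_0)\ell_0^d+C\sum_{\TT}\big(1+Y_M(Q)\big)\ell(Q)^{d-1}.$$
Here $G(Q_0)\le C\NN$. By Proposition \ref{Ybound}, generation $j$ contributes at most $CM^2\NN(j+1)$ to the sum involving $Y_M$. With \eqref{NE} we conclude that
\begin{equation}\label{packing}
\sum_{\mathcal F}N(Q)\ell(Q)^{d-1}\le C_1(\NN M^4+T).
\end{equation}

It remains to absorb $T$. For $t=2^iN_1$ with $i\ge0$, let $\TT_t=\{Q\in\TT:t<N(Q)\le2t\}$. By Lemma \ref{known}(b), a cube of $\TT_t$ has at most $D^{d-1}/2$ children in $\TT_t$. Since $N$ is monotone, every cube of $\TT_t$ is joined to a maximal one by a chain of ancestors in $\TT_t$. Apply \eqref{packing} to the family $\mathcal F_t$ of these maximal cubes:
$$\sum_{\TT_t}\ell(Q)^{d-1}\le2\sum_{\mathcal F_t}\ell(Q)^{d-1}\le\frac{2C_1}t(\NN M^4+T).$$
Summing over $i$ gives $T\le4C_1N_1^{-1}(\NN M^4+T)$. The choice $N_1=\max\{N_0,8C_1\}$ yields $T\le\NN M^4$.
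\end{proof}

\section{Measure estimates with more rough variables}\label{s6}

Now let $k\ge3$ and $p=k-1$. The following estimate replaces the Riesz representation.

\begin{lemma}\label{moment}
Let $\psi\le0$ satisfy \textup{(H)} in $B_4\subset\R^k$, and put $\Phi(x,r)=\max_{\overline B_r(x)}\psi$. Assume that $\Phi$ is finite for $r>0$, and that $\Phi(x,2r)\le\Phi(x,r)+1$ whenever $\overline B_{2r}(x)\subset B_4$. Then, for $0<\theta<1$ and $r\le1/4$,
$$\int_{B_1}\big(\Phi(x,2r)-\Phi(x,r)\big)^pdx\le C(k,\theta)\,r^\theta .$$
\end{lemma}

\begin{proof}
Truncation from below and sup-convolution preserve the hypotheses on a slightly smaller ball. By Fatou's lemma we may therefore assume that $\psi$ is semiconvex. Then $\Phi(x,r)=\max_{|e|\le1}\psi(x+re)$ is semiconvex on $B_2\times(0,1)$. Put $g=\partial_r\Phi$.

\emph{Step 1: contact points.} Let $\mathcal Z$ be the set of points where $\psi$ is touched from above by a quadratic polynomial. It has full measure, and it is a countable union of sets on which $\nabla\psi$ is Lipschitz.

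Suppose that $\Phi$ is twice differentiable at $(x,r)$, and that $z$ maximizes $\psi$ on $\overline B_r(x)$. Since $\psi(z+\cdot)\le\Phi(x+\cdot,r)$, we have $z\in\mathcal Z$ and $\nabla\psi(z)=\nabla_x\Phi$. Moreover $g=|\nabla\psi(z)|$. If $g>0$, then $z$ is unique and equals $x+r\nu$, where $\nu=\nabla\psi(z)/|\nabla\psi(z)|$.

Let $\mathcal Z_r$ consist of the points $z\in\mathcal Z$ with $\nabla\psi(z)\ne0$ that maximize $\psi$ on $\overline B_r(z-r\nu)$. These sets decrease as $r$ increases. For almost every $r$, the map $z\mapsto z-r\nu$ on $\mathcal Z_r$ covers $\{g>0\}$ exactly once, up to null sets, and the area formula applies to it. Its Jacobian is
$$\mathcal J_r=\prod_{i=1}^{k-1}(1-r\kappa_i),$$
where $\kappa_1\ge\dots\ge\kappa_{k-1}$ are the eigenvalues of $\psi''/|\nabla\psi|$ on $\nu^\perp$. Maximality gives $r\kappa_1\le1$. Put $\kappa=\max\{\kappa_1,0\}$.

We have $\Phi(x,r')\ge\psi(x+r'\nu)$, with equality at $r'=r$. So (H) implies
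\begin{equation}\label{gr}
\partial_rg\ge\psi''(\nu,\nu)\ge-\kappa g\ge-g/r\qquad\text{almost everywhere on }\{g>0\}.
\end{equation}
The singular part of $\partial_rg$ is nonnegative. Hence $rg$ is nondecreasing in $r$, and the doubling hypothesis gives $rg\le1/\log2$ for $r\le1/2$.

\emph{Step 2: integration along rays.} Let $\beta=p-\theta$, so that $\beta>k-2$. Take $0\le\chi\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_1$. Integrating $\partial_r(r^\beta g^p)$ over $0<r<1/2$ and using \eqref{gr}, we find
$$\iint\chi(x)\,g^p\,(\beta-p\kappa r)\,r^{\beta-1}dx\,dr\le C .$$
Replacing $\chi(x)$ by $\chi(z)$ costs at most $C\iint g^pr^\beta\le C\int_0^{1/2}r^{-\theta}dr\le C$. With $\varrho(z)=\sup\{r\le1/2:z\in\mathcal Z_r\}$, the area formula gives
\begin{equation}\label{rays}
\int\chi|\nabla\psi|^p\int_0^{\varrho(z)}(\beta-p\kappa r)\,\mathcal J_r\,r^{\beta-1}dr\,dz\le C.
\end{equation}

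If $\kappa>0$, the function $\mathcal J_r\mathbf 1_{\{r<\varrho\}}/((1-\kappa r)r^{k-2})$ is nonincreasing on $(0,1/\kappa)$. So the mean of $\kappa r$ for the measure $\mathcal J_rr^{\beta-1}dr$ on $(0,\varrho)$ is at most its mean for $(1-\kappa r)r^{\beta+k-3}dr$ on $(0,1/\kappa)$. The latter mean is $(\beta+k-2)/(\beta+k)$, and
$$\beta-p\,\frac{\beta+k-2}{\beta+k}=\frac{(\beta-k+2)(\beta+k-1)}{\beta+k}>0.$$
We may therefore replace $\beta-p\kappa r$ in \eqref{rays} by this positive constant. The same is trivially true if $\kappa=0$. Returning to the variable $x$, again at a bounded cost, we obtain
$$\int_0^{1/2}\!\!\int_{B_1}(rg)^p\,r^{-1-\theta}dx\,dr\le C.$$
H\"older's inequality on $(r,2r)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $k\ge3$]
Fix $0<\theta<\theta'<1$. Let $\psi$ be a profile from Proposition \ref{profile} with $b_j=0$. By \eqref{nE} and part (i) of that proposition, the maxima of $\psi$ on small balls centred in $2P_*$ are finite, and they increase by at most $C$ when the radius is doubled. After scaling and covering, Lemma \ref{moment} applies to $\tilde\psi$.

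For a child $q=P_q\times I_q$ of $Q_*$, let $\Delta_q=\sup_{RP_q}\psi-\sup_{\operatorname{int}P_q}\psi$. In the coordinates of $\tilde\psi$ we have $\Delta_q\le\Phi(x,C/D)-\Phi(x,c/D)$ for every $x$ in the image of $\frac12P_q$. Hence
$$\av_q\Delta_q^p\le CD^{-\theta'}\le\tfrac12D^{-\theta}$$
for a large power of two $D\ge dR$, which we now fix. The compactness argument of Proposition \ref{step} provides an integer $K$ such that
$$\av_qE(q)^p\le D^{-\theta}E(Q)^p\qquad\text{if }\ell\le1/K\text{ and }E(Q)\ge K(1+Y_K(Q)).$$

By \eqref{NE} we can choose $N_1$ so that $N(Q)>N_1$ implies $E(Q)\ge2K$. Suppose that such a cube has $E(Q)<K(1+Y_K(Q))$. Then $E(Q)\le2KY_K(Q)$, and each of its children satisfies $E(q)\le CN(Q)\le C\min\{\NN,Y_K(Q)\}$. In both cases,
$$\av_qE(q)^p\le D^{-\theta}E(Q)^p+C\NN^{p-1}Y_K(Q).$$

Take $\ell_0\le1/K$, and put $\ell_j=D^{-j}\ell_0$ and $\mathcal E_j=\sum_{\TT(\ell_j)}E(Q)^p\ell_j^d$. Proposition \ref{Ybound} gives
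$$\mathcal E_{j+1}\le D^{-\theta}\mathcal E_j+C\NN^p\ell_j\log(1/\ell_j).$$
Therefore $\mathcal E_j\le C\NN^p\ell_j^\theta$, and $T(\ell_j)\le C\NN^p\ell_j^{\theta-1}$. Lemma \ref{count} now bounds the nodal measure in $Q_0$ by $C\NN^{p+\gamma(1-\theta)}$. Since $\gamma$ does not depend on $\theta$, we may choose $\theta$ with $\gamma(1-\theta)\le\varepsilon$.
\end{proof}

\section{Nodal sets of Laplace eigenfunctions}\label{s7}

\begin{proof}[Proof of Theorem \ref{yau}]
The function $e^{\sqrt\lambda\,t}\phi$ is harmonic on $\mathcal M\times\R$, and its doubling index on all small balls is at most $C\sqrt\lambda$ \cite{DF,Lin}. In a chart it solves a divergence form equation with matrix $\sqrt{\det g}\,\operatorname{diag}(g^{-1},1)$. The new variable $t$ is analytic, so case (i) follows from Theorem \ref{main}.

In case (ii), let $\mathfrak g$ be the Lie algebra of Killing fields, with an invariant Euclidean norm $|\cdot|$. Let $o\ge d-k$ be the largest dimension of an orbit. We may assume that $o\ge1$, since otherwise $k=d$ and (i) holds. Let $\sigma(\xi)$ be the $o$-th largest singular value of the evaluation map $\mathfrak g\to T_\xi\mathcal M$. The function $\sigma$ is invariant and Lipschitz.

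\emph{Step 1: $1/\sigma$ is integrable.} We prove this for every nontrivial isometric action of a compact connected group on a closed connected manifold, by induction on the dimension.

Suppose that $\sigma(\xi)=0$. By the slice theorem, $\sigma$ is comparable near $\xi$ to the corresponding function for the linear action of the identity component of the isotropy group on the normal space to the orbit. That function is homogeneous of degree one. It depends only on the component in $V$, the orthogonal complement of the fixed vectors, and $\dim V\ge2$. Its reciprocal is integrable on the unit sphere of $V$ by induction, and $\int_0^1r^{\dim V-2}dr<\infty$. This proves the claim.

Since $\sigma$ is Lipschitz, it follows that the $\delta$-neighbourhood of $\{\sigma=0\}$ has volume $o(\delta)$. Thus $\{\sigma=0\}$ is $\Hh^{d-1}$-null.

\emph{Step 2: uniform charts.} Suppose that $\sigma(\xi)>0$, and put $r=c\sigma(\xi)$ with $c$ small. Choose $K_1,\dots,K_o\in\mathfrak g$ with $|K_i|\le c$ such that the vectors $K_i(\xi)/r$ are orthonormal. Identify their orthogonal complement with $\R^{d-o}$, and consider the map
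$$(x,y)\longmapsto\exp(y\cdot K)\,\exp_\xi(rx).$$
The first factor is an isometry. The coefficients of the pullback of $r^{-2}g$ are therefore inner products, at the point $\exp_\xi(rx)$, of the vectors $\partial_{x_l}$ and the Killing fields
$$\sum_{j\ge0}\frac{(-\ad(y\cdot K))^j}{(j+1)!}K_i .$$
Define $\|K\|=|K(\xi)|/r+|K|$. Then $\|K_i\|\le2$, and $\|[K,K']\|\le C\|K\|\|K'\|$ uniformly in $\xi$. This norm also controls the $C^1$ norm of $K$ on the unit ball about $\xi$ for the metric $r^{-2}g$. So the coefficients are entire in $y$, with Lipschitz bounds on bounded sets that are uniform in $\xi$. They form the identity matrix at the origin.

Theorem \ref{main}, applied on a ball of fixed radius, now gives
$$\Hh^{d-1}\big(\Gamma(\phi)\cap B_{c'\sigma(\xi)}(\xi)\big)\le C\sigma(\xi)^{d-1}F_k(\sqrt\lambda).$$
A Vitali covering of $\{\sigma>0\}$ by these balls satisfies $\sum_i\sigma(\xi_i)^{d-1}\le C\int_{\mathcal M}\sigma^{-1}<\infty$. Summing completes the proof.
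\end{proof}

\section{Degenerate or singular operators and fractional powers}\label{s8}

Here $d=n+1$, $L=\dv_z(A\nabla_z)$, and constants may also depend on $a$. We first compare $v$ near $\Sigma$ with a solution of a uniformly elliptic equation.

\begin{lemma}\label{tan}
Let $v$ be a bounded even solution of \eqref{ext} in $B_1$. There is $c>0$, depending only on $n,a,\Lambda$, such that for $|z|<c$ the function $v(z,\cdot)$ extends holomorphically to $\{|t|<c\}$, with $|v|\le C\sup_{B_1}|v|$.
\end{lemma}

\begin{proof}
Extend $A$ to $\R^n$. Let $\mathcal L=L+t^{-a}\partial_t(t^a\partial_t)$ act on $L^2(\R^n\times\R_+,t^a\,dz\,dt)$ with the Neumann condition. Its heat kernel at time $\sigma$ is the product of two kernels. The first is that of $L$, which is at most $C\sigma^{-n/2}e^{-|z-z'|^2/(C\sigma)}$ by \cite{Ar}. The second is the Bessel kernel
$$\sigma^{-(1+a)/2}e^{-(t^2+t'^2)/(4\sigma)}\,\mathcal I\Big(\frac{tt'}{2\sigma}\Big),\qquad\mathcal I(\zeta)=c_a\zeta^{(1-a)/2}I_{(a-1)/2}(\zeta).$$
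The function $\mathcal I$ is even and entire, and $|\mathcal I(\zeta)|\le Ce^{2|\zeta|}$.

Take a radial $\chi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. Then $g=\mathcal L(\chi v)$ vanishes on $B_{1/2}$, and its weighted $L^2$ norm is at most $C\sup|v|$ by Caccioppoli's inequality. We have
$$\chi v=e^{\mathcal L}(\chi v)-\int_0^1e^{\sigma\mathcal L}g\,d\sigma .$$
For small $z$, small complex $t$ and $(z',t')\in\operatorname{supp}g$, the kernel is holomorphic in $t$ and bounded by $Ce^{-c/\sigma}$. The first term is entire in $t$ and locally bounded by $C\sup|v|$. The lemma follows.
\end{proof}

Near $\Sigma$ we can therefore write $v=\sum_jf_j(z)t^{2j}$, and the equation becomes $Lf_j=-(2j+2)(2j+1+a)f_{j+1}$. We use the classical Sonine--Poisson transform,
$$w=\sum_j\gamma_jf_j(z)t^{2j},\qquad\gamma_j=\prod_{i=0}^{j-1}\frac{2i+1+a}{2i+1}.$$
Since $C^{-1}2^{-j}\le\gamma_j\le C2^j$, the series converges in a fixed neighbourhood of $\Sigma\cap B_{3/4}$. It solves $Lw+\partial_t^2w=0$ in distributions, hence weakly because $A$ is Lipschitz. On $\Sigma$ we have $w=v$ and $\partial_tw=0$. Apply the rescaled Lemma \ref{tan} to $v$, and also to $w$ with $a=0$. Cauchy's estimates then give
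\begin{equation}\label{vw}
\sup_{B_{cr}(X)}|w|\le C\sup_{B_r(X)}|v|,\qquad\sup_{B_{cr}(X)}|v|\le C\sup_{B_r(X)}|w|
\end{equation}
for $X\in\Sigma\cap B_{3/4}$ and small $r$.

We also need propagation of smallness. For every ball $B\subset B_{3/4}$,
\begin{equation}\label{prop}
\sup_{B_{1/2}}|v|\le C\big(\sup_B|v|\big)^\alpha\big(\sup_{B_1}|v|\big)^{1-\alpha},
\end{equation}
where $C$ and $\alpha>0$ may depend on the radius of $B$. Indeed, evenness and the interior three ball inequality carry the smallness to $B_{3/4}\cap\{|t|\ge c'\}$ for any fixed $c'>0$. Lemma \ref{tan} and the two constants theorem in the variable $t$ carry it across $\Sigma$.

\begin{proof}[Proof of Theorem \ref{deg}]
Consider a ball of radius at most $t_0/2$ centred at height $t_0>0$. After rescaling, the matrix $(t/t_0)^a\overline A$ belongs to a fixed class $\mathcal A_k(\Lambda')$ on this ball. Thus Theorem \ref{main} and \eqref{prop} control the nodal set at any fixed distance from $\Sigma$. By symmetry, it remains to treat small cubes $Q=P\times[0,\ell]$.

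Let $N_w(Q)$ be the doubling index of $w$. For cubes of a fixed small size, \eqref{vw} and \eqref{prop} give $N_w(Q)\le C\NN(v)$. Assume $N_0\ge2$, and define
$$\mathfrak n(Q)=\begin{cases}\max\{N_w(Q),N_0\}&\text{if $v$ has a zero in }Q,\\0&\text{otherwise.}\end{cases}$$
This quantity is monotone under inclusion. We claim that, for a fixed large $D$, one of the $D^n$ children of $Q$ that touch $\Sigma$ satisfies $\mathfrak n(q)\le\mathfrak n(Q)/2$.

If $N_w(Q)\ge2N_0$, the claim follows from Lemma \ref{known}(b). Otherwise, let $X$ be the centre of the bottom face of $Q$, and normalize so that $\sup_{B_\ell(X)}|w|=1$. The doubling index is bounded. Compactness and uniqueness in the Cauchy problem therefore give a point of $\Sigma\cap B_{c\ell/2}(X)$ where $|v|=|w|\ge c'>0$. By \eqref{vw}, $|v|\le C$ on $B_{c\ell}(X)$. The H\"older estimate of \cite{FKS} shows that $v$ has no zero in a child containing that point, provided $D$ is large. This proves the claim.

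Summing over the cubes of generation $j$ that touch $\Sigma$, we obtain
\begin{equation}\label{decay}
\sum_Q\mathfrak n(Q)\ell(Q)^n\le C\NN(v)\Big(1-\frac1{2D^n}\Big)^j .
\end{equation}
In particular $\Gamma(v)\cap\Sigma\cap B_{1/2}$ is $\Hh^n$-null.

Finally, consider the layer $Q\cap\{\ell/D^2\le t\le\ell/D\}$ of a cube with $\mathfrak n(Q)>0$. If $D$ is large, \eqref{vw} shows that $v$ has doubling index at most $C\mathfrak n(Q)$ on the balls of radius $4\ell/D$ centred on $Q\cap\Sigma$. By the rescaled \eqref{prop}, the layer is covered by boundedly many balls, at distance from $\Sigma$ comparable to their radii, on which the doubling index is also at most $C\mathfrak n(Q)$. Theorem \ref{main} bounds the nodal measure in the layer by
$$CF_k(\mathfrak n(Q))\,\ell^n\le C\,\frac{F_k(\NN(v))}{\NN(v)}\,\mathfrak n(Q)\,\ell^n,$$
because $F_k(N)/N$ is nondecreasing. Summing over all generations by means of \eqref{decay} completes the proof.
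\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S.~B. Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.

\bibitem{Ar} D.~G. Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.}, 73:890--896, 1967.

\bibitem{CS} L.~Caffarelli and L.~Silvestre. An extension problem related to the fractional Laplacian. \emph{Comm. Partial Differential Equations}, 32:1245--1260, 2007.

\bibitem{DF} H.~Donnelly and C.~Fefferman. Nodal sets of eigenfunctions on Riemannian manifolds. \emph{Invent. Math.}, 93:161--183, 1988.

\bibitem{FKS} E.~Fabes, C.~Kenig, and R.~Serapioni. The local regularity of solutions of degenerate elliptic equations. \emph{Comm. Partial Differential Equations}, 7:77--116, 1982.

\bibitem{GL} N.~Garofalo and F.-H. Lin. Monotonicity properties of variational integrals, $A_p$ weights and unique continuation. \emph{Indiana Univ. Math. J.}, 35:245--268, 1986.

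\bibitem{HS} R.~Hardt and L.~Simon. Nodal sets for solutions of elliptic equations. \emph{J. Differential Geom.}, 30:505--522, 1989.

\bibitem{He} H.~Hezari. Upper bounds on the size of nodal sets for Gevrey and quasianalytic Riemannian manifolds. \emph{Comm. Math. Phys.}

\bibitem{Li} L.~Li. Upper bounds for nodal sets of Laplace eigenfunctions on Denjoy--Carleman manifolds. arXiv:2611.37097, 2026.

\bibitem{Lin} F.-H. Lin. Nodal sets of solutions of elliptic and parabolic equations. \emph{Comm. Pure Appl. Math.}, 44:287--308, 1991.

\bibitem{Lo1} A.~Logunov. Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure. \emph{Ann. of Math.}, 187:221--239, 2018.

\bibitem{Lo2} A.~Logunov. Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture. \emph{Ann. of Math.}, 187:241--262, 2018.

\bibitem{LM} A.~Logunov and E.~Malinnikova. Quantitative propagation of smallness for solutions of elliptic equations. In \emph{Proceedings of the ICM}, Rio de Janeiro, 2018. arXiv:1711.10076.

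\bibitem{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili, and F.~Nazarov. The sharp upper bound for the area of the nodal sets of Dirichlet Laplace eigenfunctions. \emph{Geom. Funct. Anal.}, 31:1219--1244, 2021.

\bibitem{OA1} OpenAI. Sharp nodal length on smooth surfaces. Preprint, September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI. Smooth counterexamples to Yau's nodal upper bound in dimensions three and four. Preprint, September 2026, github.com/openai/math.

\bibitem{OA3} OpenAI. Power-law violations of Yau's nodal upper bound. Preprint, September 2026, github.com/openai/math.

\bibitem{RZ} L.~Robbiano and C.~Zuily. Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients. \emph{Invent. Math.}, 131:493--539, 1998.

\bibitem{STT} Y.~Sire, S.~Terracini, and G.~Tortone. On the nodal set of solutions to degenerate or singular elliptic equations with an application to $s$-harmonic functions. arXiv:1808.01851, 2018.

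\bibitem{StT} P.~R. Stinga and J.~L. Torrea. Extension problem and Harnack's inequality for some fractional operators. \emph{Comm. Partial Differential Equations}, 35:2092--2122, 2010.

\bibitem{Ta} D.~Tataru. Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem. \emph{Comm. Partial Differential Equations}, 20:855--884, 1995.

\bibitem{XYZ} L.~Xu, S.-T. Yau, and C.~Zhang. Nodal sets of Laplace eigenfunctions: sharp exponents in polynomial upper bounds for the Hausdorff measure. arXiv:2612.37358, 2026.

\bibitem{Yau} S.-T. Yau. Problem section. In \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, pages 669--706. Princeton Univ. Press, 1982.

\end{thebibliography}

\end{document}
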